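# Sporadic simplicial line arrangements have quadratically many double points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant ε > 0 such that every simplicial arrangement of n lines in the real projective plane with fewer than εn² double points belongs to one of Grünbaum's three infinite families. Panov and Tahar had proved this for large arrangements with O(n) double points.

## 1. Introduction

An arrangement 𝒜 of n lines in ℝP² is *simplicial* if all its faces are triangles. The *order* ord V of a vertex V is the number of lines through it, and t_k is the number of vertices of order k. Three infinite families of simplicial arrangements are known:

- ℛ(0): near-pencils, in which all lines but one are concurrent;
- ℛ(1): the sides and symmetry axes of a regular m-gon;
- ℛ(2): the same for even m, together with the line at infinity.

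All other simplicial arrangements are *sporadic*. Grünbaum conjectured that there are finitely many sporadic combinatorial types (see [Gr]).

**Previous results.** Cuntz [Cu] classified the simplicial arrangements with n ≤ 27, and Cuntz and Mücksch [CM] classified the supersolvable ones. Silva [Si] recently found a sporadic example with 51 lines, disproving the conjectured bound of 37.

The best result we know in terms of double points is due to Panov and Tahar [PT, Theorem 1.5]: for each K, only finitely many sporadic arrangements have t₂ ≤ Kn. Their proof uses the structure theorem of Green and Tao [GT], which requires n ≥ exp exp(CK^C). It therefore gives t₂ ≥ n(log log n)^c for large sporadic arrangements, with some c > 0.

**New results.**

**Theorem 1.** *There is an absolute constant ε > 0 such that every sporadic simplicial arrangement of n lines has at least εn² double points.*

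Every arrangement has t₂ < n²/2, so any bound of larger order would be equivalent to Grünbaum's conjecture. We do not prove that conjecture. Our constant is effective but very small.

We also extend the exclusion of irreducible cubics in [PT, Proposition 1.7] to curves of any degree, with a smaller proportion of exceptional lines.

**Corollary 2.** *For each d, there are only finitely many combinatorial types of simplicial arrangements in which all but at most εn/2 lines are dual to points of a curve of degree at most d containing no line.*

**Method.** If t₂ < εn², the arrangement looks like a triangular grid near most vertices. As observed in [GT, §4], the lines of such a grid are dual to points of a cubic. We use this observation, but not the structure theorems of [GT].

Simpliciality forces each grid to extend to a hexagon or strip whose long sides have one of three explicit forms. Two of these forms give long convex paths in the arrangement. We count those paths by adapting Dey's crossing-number argument for convex chains [De], and deduce that most vertices lie in grids of size comparable to n. Such a grid must then cover the whole plane. Cubics consisting of three concurrent lines need a separate argument, given in Section 4.

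## 2. Preliminaries

Throughout, 𝒜 is simplicial and is not a near-pencil. An asterisk denotes projective duality. A *convex polygon* is a compact convex polygon in some affine chart; no three of the lines containing its sides are concurrent. If the 2k edges at a vertex of order k are numbered cyclically, two of them are collinear exactly when their numbers agree modulo k.

We use the following known facts.

**(F1)** [PT, Lemma 2.3 and Proposition 2.5] Two vertices are joined by at most one edge, so a face is determined by its vertices. The *star* of a vertex of order k, meaning the union of the faces at it, is a convex polygon with at least k sides. In particular k ≤ n/2.

**(F2)** Euler's formula gives Melchior's identity t₂ = 3 + Σ_{k≥4}(k−3)t_k. Hence t₂ ≥ 3 and Σ_{k≠3} k t_k ≤ 6t₂.

**(F3)** [Be] There is an absolute κ > 0 such that n lines, no more than n/2 of them concurrent, have at least κn² vertices.

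**(F4)** [ACNS] A drawing of a simple graph with n vertices and E ≥ 4n edges has at least E³/(64n²) crossings.

**(F5)** (Chasles; see [GT, §4].) If two cubics meet in exactly nine distinct points, every cubic through eight of them contains the ninth.

**(F6)** [Di, §1.1] Let Γ be a reduced complex plane cubic and J = Pic⁰(Γ), written additively. Then J is an elliptic curve if Γ is smooth, ℂ^× if Γ is singular with only nodes, and ℂ otherwise. Each component of the smooth locus can be identified with J so that the following holds. Three smooth points, counted with multiplicity, are cut out by a line if and only if they sum to zero and each component of degree d contains d of them.

For τ ∈ J, we write p+τ for the translate of a smooth point p within its component.

Let R be a large constant, to be fixed in Section 8, and assume n is large in terms of R. **Implied constants are absolute, and in particular independent of R, unless a subscript indicates otherwise.**

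A vertex is *deep* if every vertex within graph distance 2R of it is a triple point. A triple point that is not deep is joined to a non-triple vertex by a path of at most 2R edges through triple points. So (F2) gives

$$\sum_{V\text{ not deep}}\operatorname{ord}V=O_R(t_2).\tag{1}$$

## 3. The cubic at a deep vertex

Let Λ = {(i,j,k) ∈ ℤ³ : i+j+k = 0}, viewed as the triangular lattice with unit edges in a Euclidean plane 𝔼. Neighbours differ by a permutation of (1,−1,0).

A *row* is a line of 𝔼 on which i, j or k is an integer constant. An *altitude* is a line on which i−j, j−k or k−i is an integer constant. Put H_m = {(i,j,k) ∈ Λ : |i|,|j|,|k| ≤ m}.

A *model* consists of a reduced real cubic Γ in the dual plane, an element h ∈ J of order greater than 10 (possibly infinite), and three sequences of real smooth points

$$a_i=a_0+ih,\qquad b_j=b_0+jh,\qquad c_k=c_0+kh,$$

where a₀, b₀, c₀ are cut out by a line. The dual lines A_i, B_j, C_k are the *model lines*. There is one for each row, and they need not belong to 𝒜.

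For u = (i,j,k) ∈ Λ, let φ(u) ∈ ℝP² be dual to the line cutting out a_i, b_j, c_k. We freely re-index models by symmetries of Λ. Bézout's theorem gives three properties.

- **(M1)** The lines through φ(u) whose duals lie on Γ are exactly A_i, B_j, C_k.
- **(M2)** A component of degree d carries exactly d of the three sequences.
- **(M3)** Ten consecutive terms of each sequence determine the model.

Call u *clean* if A_i, B_j, C_k are distinct and are exactly the lines of 𝒜 through φ(u). Call a lattice triangle *facial* if φ maps its vertices to the three vertices of a face. A subset of 𝔼 is *realized* if all its lattice points are clean and every lattice triangle with at least two vertices in it is facial.

**Lemma 3.** *Let ρ = ⌊R/3⌋. Each deep vertex V has a model with φ(0) = V in which H_{ρ−1} is realized.*

*Proof.* Give every face the unit equilateral metric. This metric is flat away from the non-triple vertices. Graph distance from V, extended affinely over faces, is 2-Lipschitz, so there is no such vertex within metric distance R of V. The exponential map ψ at V is thus a local isometry on the disc of radius R in 𝔼, taking lattice triangles to faces.

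Opposite edges at a triple point are collinear, so ψ takes rows into lines A_i, B_j, C_k of 𝒜. Those with indices in [−ρ,ρ] are distinct. For different families, this holds because the rows cross inside the disc. If A_i = A_{i′} with i ≠ i′, then the row j = 0 runs all the way around B₀ in at most 2ρ steps through triple points, giving n ≤ 4ρ+1. The other two families are similar.

Let a_i, b_j, c_k be the dual points. For u = (i,j,k) ∈ H_{ρ−1}, consider the nine points a_{i+m}, b_{j+m}, c_{k+m} with m ∈ {−1,0,1}. The six neighbours of ψ(u), taken alternately, give two triples of dual lines meeting in exactly these points. So (F5) applies at each such u.

Choose a real cubic Γ through eight of the nine points for u = 0 and through a₂. It contains the ninth. Applying (F5) successively at

(1,−1,0), (1,0,−1), (0,−1,1), (−1,0,1), (−1,1,0)

adds b₋₂, c₋₂, c₂, a₋₂, b₂. If all points with indices in [−m,m] lie on Γ, where 2 ≤ m < ρ, then (F5) at (m,−1,1−m) adds a_{m+1}. The other five new points follow symmetrically. Thus Γ contains all points with indices in [−ρ,ρ].

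No line ψ(u)* with u ∈ H_ρ is a component of Γ. Such a line contains only three of our points, so the residual conic would contain all the others. That conic would then contain at least three lines ψ(u′)*, which is impossible. Hence each ψ(u)* meets Γ transversally in three smooth points, and Γ is reduced.

Suppose three functions with values in an abelian group satisfy f₁(i)+f₂(j)+f₃(k) = const on H_ρ. Comparing neighbouring points shows that they are arithmetic progressions with a common difference. Applied to the indicator function of a component, this shows that each of our sequences lies on one component. Applied in J, it gives the common difference h, whose order exceeds 2ρ.

Extend the sequences to all integer indices; the new points are fixed by complex conjugation. Then φ = ψ on H_ρ, which proves the lemma. ∎

Fix such a model for each deep vertex. The model and the vertex are called *affine* if Γ consists of three concurrent lines.

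## 4. Affine models

**Proposition 4.** *There are O(t₂) affine deep vertices.*

In an affine model, choose coordinates with a_i = (−1,α_i), b_j = (1,β_j) and c_k = (0,γ_k). Collinearity means α_i+β_j = 2γ_k, so α and β are arithmetic progressions with the same nonzero difference. The slope and intercept of the line a_i b_j are then independent affine functions of (i,j).

Thus φ extends to an identification of 𝔼 with an affine chart of ℝP², and we work in this chart. The lattice triangles in H_{ρ−1} are faces. (The edge joining two neighbouring lattice points is the finite segment, since the complementary segment contains other vertices.)

An *obstacle* is a row not in 𝒜, or a line of 𝒜 in this chart that is neither a row nor an altitude. Each midpoint of a lattice edge lies on exactly one altitude. Call the midpoint *marked* if that altitude belongs to 𝒜 and no obstacle passes within distance 2. Marked points are double points.

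Let r ≥ R/5 be the distance from V to the nearest obstacle. It is finite because 𝒜 is finite.

**Lemma 5.** *The disc B(V,r) contains at least cr² marked points, for an absolute c > 0.*

*Proof.* Let Ω be the component of the complement of the obstacles that contains V. It is open and convex, and it contains B(V,r). Let z be a point of ∂Ω at distance r from V.

Use the coordinates x = i+j and y = i−j. Lattice points are integer points with x ≡ y (mod 2). Rows have slope ±1 or ∞, and altitudes have slope 0 or ±3. The horizontal altitudes are the lines y = p with p ∈ ℤ. After a lattice symmetry, the tangent to the disc at z has slope σ ∈ [0,1], and the disc lies below it. Call a line *transversal* if its slope differs from σ by at least 1/10.

Near z, the convex curve ∂Ω lies between the circle and its tangent. So, for a small absolute θ > 0:

- Over |x−x(z)| ≤ θr, the upper boundary of Ω is the graph of a concave function g with slopes within 1/20 of σ.
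- Every transversal line passing within θr of this graph meets B(V,(1−θ)r) in a chord of length at least θr.

Divide the middle half of the graph into *windows*, lying over intervals [x₀,x₀+10] with x₀ ∈ 10ℤ. Below, "near" means within distance 10. A transversal row near a window meets the disc, so it belongs to 𝒜.

We claim that *some transversal altitude of 𝒜 passes near each window*. Suppose this fails for some window.

*Case 1: σ < 1/10.* All rows near the window belong to 𝒜, so the window lies on lines of 𝒜. All nearby altitudes of 𝒜 are horizontal.

Suppose p < g < p+1 on [x,x+1], where p and x are integers. By reflection we may assume (x+1,p) ∈ Λ. Take the lattice triangle with vertices (x,p−1), (x+1,p), (x,p+1). Keep its part below the graph, and if the line y = p belongs to 𝒜, keep only the part above that line. The result is a face with at least four corners: two on the vertical side, the point (x+1,p), and the point where the graph crosses the upper side. This is impossible.

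So g takes an integer value on every interval [x,x+1] of the window. Since its slopes have absolute value less than 1/2, these integers are all equal. By concavity, g equals this integer on an interval. Then some obstacle is an altitude, a contradiction.

*Case 2: σ ≥ 1/10.* No altitude of 𝒜 is near the window, and g has slopes in [1/20, 21/20].

Near the window, two neighbouring lattice points of Ω are triple points joined by an edge. The faces on that edge are therefore lattice triangles. This gives a rule: *if two vertices of a lattice triangle lie in Ω, the third lies in its closure.*

Suppose x is an integer and (x,g(x)) ∉ Λ. Choose p with (x,p±1) ∈ Λ and p−1 < g(x) < p+1. The rule gives g(x+1) ≤ p, and hence g(x−1) < p. Applied to the triangle (x,p−1), (x−1,p−2), (x−1,p), it then gives g(x−1) ≤ p−2. Therefore

$$g(x)-g(x-1)>1>g(x+1)-g(x).$$

By concavity, this holds for at most one x.

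So the window contains lattice points over three consecutive integers. Their successive height differences are odd, and hence equal 1. By concavity, the window contains a lattice edge from some u to u′ = u+(1,1). The row uu′ is then an obstacle.

But u and u′ are vertices of 𝒜, since each lies on two transversal rows. They are consecutive neighbours of the triple point u+(1,−1) ∈ Ω. By simpliciality the row uu′ belongs to 𝒜, a contradiction. This proves the claim.

A transversal line passes near O(1) windows. So at least a constant times r altitudes of 𝒜 meet B(V,(1−θ)r) in chords of length at least θr. Midpoints occur at spacing √3 along these chords, and all of them are marked. ∎

*Proof of Proposition 4.* Group the affine deep vertices by their model, up to re-indexing. Within one group, Vitali's covering lemma gives disjoint discs B(V,r) whose threefold dilates cover the group. Each dilate contains O(r²) lattice points. By Lemma 5, the size of the group is at most a constant times the number of marked points of its model.

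It remains to see that a double point is marked for only O(1) groups. Its four neighbours in 𝒜 are the two ends of a lattice edge and, on each side of that edge, the centre or the apex of the adjacent lattice triangle. These four points are in general position, so each of the O(1) possible assignments determines the projective identification of 𝔼. ∎

## 5. Growing the grid

Fix the model of a deep vertex. The sides of a facial triangle map into the model lines of their rows.

**Lemma 6.**

*(a) If p is clean and p±e are neighbours of p, then φ(p−e) ≠ φ(p+e).*

*(b) Two facial triangles sharing an edge with a clean endpoint give different faces. If both ends of an edge are clean and one triangle on it is facial, then so is the other.*

*(c) If three consecutive points p−e, p, p+e of a row lie in a realized set, then the six triangles at p are facial and give the six faces at φ(p).*

*(d) Let v₁,…,v₄ be consecutive points of a row in a realized set. Let u₁, u₂, u₃ be the apexes of the lattice triangles on v₁v₂, v₂v₃, v₃v₄, on one side of the row. Then u₂ is clean, and the triangles u₂u₁v₂, u₂v₂v₃, u₂v₃u₃ are facial.*

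*Proof.* (a) Say p = (i,j,k) and e = (1,−1,0). Equality would give {a_{i−1}, b_{j+1}} = {a_{i+1}, b_{j−1}}. Then 2h = 0 or a_i = b_j, and both are false.

(b) At the clean endpoint, the two triangles use different pairs of lines. This proves the first statement. For the second, let pqr be facial and let pqr′ be the other triangle. The second face on the edge φ(p)φ(q) is bounded by the third line through φ(p) and the third line through φ(q). These are the model lines of the rows pr′ and qr′, so they meet at φ(r′).

(c) By (a), the edges from φ(p) to φ(p±e) are opposite. By (b), the four faces on them come from the four corresponding lattice triangles. So φ maps the six neighbours of p bijectively to those of φ(p). It preserves opposite pairs and these four adjacencies, and hence the cyclic order.

(d) The triangles are facial by (c) at v₂ and v₃. By (b), the edges from φ(u₂) to φ(u₁), φ(v₂), φ(v₃), φ(u₃) are consecutive. The first and the last lie on the model line of the row u₁u₂u₃. So the order of φ(u₂) divides 3, and therefore equals 3. Its three lines are the model lines. ∎

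Let μ₁,…,μ₆ be the linear forms

$$i-j,\quad i-k,\quad j-k,\quad j-i,\quad k-i,\quad k-j,$$

with indices modulo 6. They satisfy μ_{ν−1}+μ_{ν+1} = μ_ν and μ_{ν+3} = −μ_ν. The hexagon K₀ = {μ_ν ≤ ρ−1 for all ν} is realized, because its lattice points lie in H_{ρ−1}.

A *region* is a set K ⊇ K₀ of one of the following two kinds, where the β_ν are integers.

- A *hexagon* {μ_ν ≤ β_ν for all ν}, with ℓ_ν := β_{ν−1}+β_{ν+1}−β_ν ≥ 10 for all ν. Its side ν has length ℓ_ν/√3. Put w = min_ν(β_ν+β_{ν+3}).
- A *strip* {−β_{ν+3} ≤ μ_ν ≤ β_ν}, for a single ν. Put w = β_ν+β_{ν+3}.

We call w the *width* of K; it is at least R/2. The minimal Euclidean width of K is w/2. A planar convex body has inradius at least a third of its minimal width (Blaschke), so K contains a disc of radius w/6.

For a hexagon we have

$$\ell_{\nu+1}+\ell_{\nu+2}=\beta_\nu+\beta_{\nu+3}\ge w.\tag{2}$$

Call side ν *long* if ℓ_ν ≥ w/2. Both sides of a strip are long. By (2), **every hexagon has two non-parallel long sides**.

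**Lemma 7.** *If a region of width w is realized, then h has order at least w/10, and each of the three sequences contains at least w/10 distinct points of 𝒜\*. Moreover, there is a realized region that is maximal under inclusion.*

*Proof.* Suppose Nh = 0 with 0 < N < w/10. Then φ is NΛ-periodic. Every lattice point is congruent modulo NΛ to one that lies in the region together with its neighbours. By Lemma 6(c), φ(Λ) is a set of triple points closed under adjacency. This contradicts t₂ ≥ 3.

The inscribed disc contains lattice points on at least w/10 consecutive rows in each direction. This gives the second claim, and also w ≤ 10n.

If some strip is realized, take a widest one. Otherwise it suffices to exclude an infinite increasing chain of realized hexagons. In such a chain, some β_ν+β_{ν+3} stays bounded, so β_ν and β_{ν+3} are eventually constant. By (2), the union contains half of the corresponding strip. Since 𝒜 is finite, h then has finite order. By periodicity the whole strip is realized, a contradiction. ∎

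For each deep vertex, fix a maximal realized region K.

## 6. The sides of a maximal region

**From now on, all models are non-affine.**

Consider a long side of K, and re-index so that it is side 1. The lattice points on the next altitude, μ₁ = β₁+1, are x_t = x₀+t(1,1,−2) for t ∈ ℤ. Put

$$e=(0,1,-1),\qquad p_t=x_t+e,\qquad q_t=x_t+(-1,1,0).$$

The neighbours of x_t with μ₁ ≤ β₁+1 are exactly p_{t−1}, q_t, p_t. Write X_t, P_t, Q_t for the images of x_t, p_t, q_t under φ.

Call t (or x_t) *central* if every lattice point within distance 50 of x_t that has μ₁ ≤ β₁ lies in K. This excludes only O(1) values at each end of the side. So there are more than w/10 consecutive central values.

**Lemma 8.** *For central t, the vertex X_t is not a triple point.*

*Proof.* The edges from X_t to P_{t−1}, Q_t, P_t are consecutive, and they lie on the three model lines of x_t. So if X_t is triple, then x_t is clean. By Lemma 6(b), K ∪ {x_t} is realized.

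Let K′ be the region obtained by increasing β₁ by one. Its new lattice points are the x_m, for m in an interval containing t. We add them one at a time.

Suppose x_m has been added and x_{m+1} ∈ K′. The point z = x_m+3e lies in K. For a strip this is clear. For a hexagon,

$$\mu_1(z)=\beta_1-2,\qquad \mu_2(z)=\mu_2(x_{m+1})\le\beta_2,\qquad \mu_3(z)\le\beta_2-\beta_1+2=\beta_3-\ell_2+2\le\beta_3,$$

while μ₅ and μ₆ decrease in the direction e. By convexity of K′, the points x_m+e = p_m and x_m+2e = q_{m+1} also lie in K.

Apply Lemma 6(d) to x_m, p_m, q_{m+1}, z, with u₂ = x_{m+1} and u₃ = p_{m+1}. It shows that x_{m+1} is clean and that each of its edges to p_m, q_{m+1}, p_{m+1} lies in a facial triangle. By Lemma 6(b), the set remains realized when x_{m+1} is added.

The other direction is symmetric. So K′ is realized, contradicting maximality. ∎

For central t, five consecutive neighbours of the triple point P_t are

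$$X_t,\quad Q_t,\quad \varphi(p_t+(-1,1,0)),\quad Q_{t+1},\quad X_{t+1}.$$

Let Y_t be the sixth. It lies on the C-line of p_t, and P_tX_tY_t and P_tY_tX_{t+1} are faces. The same description holds at P_{t−1}. Hence X_t has consecutive edges, which we number 0,…,4, leading to

$$Y_{t-1},\quad P_{t-1},\quad Q_t,\quad P_t,\quad Y_t.\tag{3}$$

Edges 1, 2, 3 lie on the B-, C- and A-lines of x_t respectively.

Let a, b, c be the points of the three sequences associated with x₀. For τ ∈ J, let λ(τ) be the line cutting out a+τ, b+τ, c−2τ. Thus X_t* = λ(th). We call the side

- *folded* if a = b;
- *straight* if a ≠ b and all the lines λ(τ) pass through one point f;
- *curved* otherwise.

The side is folded exactly when edges 1 and 3 in (3) are collinear, that is, when X_t is a double point.

Otherwise X_t has order at least 4, by Lemma 8. By (M1), edges 0 and 4 then lie on *foreign* lines, meaning lines of 𝒜 whose duals are not on Γ.

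**Lemma 9.** *If the side is folded or straight, then Γ is the union of an irreducible conic, carrying the a_i and b_j, and a line, carrying the c_k. Moreover:*

*(a) On a folded side, Y_{t−1} = Y_t for central t.*

*(b) On a straight side, b−a is the unique element of order 2 in J. For central t, edges 0 and 4 at X_t lie on the line f\*.*

*Proof.* On a folded side, X_t is double, so edges 0 and 4 coincide. This gives (a). The C-lines of four consecutive points p_t are distinct and pass through the common point Y_t. So the component carrying the c_k is a line. Since a = b, the other two sequences share a component, which is a conic by (M2).

Now let the side be straight. Then f ∉ Γ, since a given point of Γ lies on λ(τ) for only finitely many τ.

Let d_A, d_B, d_C be the degrees of the components carrying the three sequences. Let D be the degree of doubling on J. It equals 4, 2 or 1 according as J is an elliptic curve, ℂ^× or ℂ. We can compute the degree of the map τ ↦ λ(τ), into the pencil at f, by projecting each of the three components from f. This gives

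$$d_A=d_B=D\,d_C.$$

If Γ consists of three lines, then D = 1. The lines are then concurrent, which we have excluded.

In the other cases, a and b lie on the same component, and λ(τ+b−a) = λ(τ), because both lines join f to b+τ. If Γ is irreducible, then again D = 1 and J = ℂ. But a nonconstant rational function on ℂ has no nonzero period. So d_A = d_B = 2, d_C = 1 and J = ℂ^×. As λ has degree 2, its period b−a has order 2.

The real line F = f* contains all the X_t. The faces P_tX_tY_t and P_tY_tX_{t+1} form a sector of the convex star of P_t with angle less than π, so their union is convex. Hence F leaves X_t in the closed sector between edges 3 and 4. Likewise, it leaves X_t in the closed sector between edges 0 and 1.

The line F contains neither edge 1 nor edge 3, since f ∉ Γ. As X_t has order at least 4, these two rays of F can be opposite only if they are edges 0 and 4. ∎

A *wall of size s*, where R/40 ≤ s ≤ w/10, consists of s consecutive central values t on a folded or curved side. Its *flags* are the ordered faces (X_t,P_t,Q_t) for these t.

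Its *path* is the concatenation of the paths X_tP_tX_{t+1} in the folded case, and of the paths X_tY_tX_{t+1} in the curved case. It has no backtracking.

**Lemma 10.** *The path of a wall runs along the boundary of a convex polygon Π, which is a union of faces. It uses at least s/6 distinct lines, and in the curved case these are foreign. Every face in Π at an inner vertex of the path has some P_t of the wall as a vertex.*

*Proof.* By Lemma 7, the s elements th are distinct.

In the folded case, let Π be the star of the common point Y = Y_t. The edges X_tP_t lie on s distinct A-lines. The faces in question are YX_tP_t and YP_tX_{t+1}.

In the curved case, fix a point f of the dual plane. It lies on λ(τ) exactly when det(f, a+τ, b+τ) = 0. This determinant is a section of a line bundle of degree at most 3+3 on the smooth completion of J. It is not identically zero, because the side is not straight. So any line contains X_t for at most six of our values t, and the path uses at least s/6 lines. They are foreign, as noted before Lemma 9.

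The union of the open stars of the wall's vertices P_t and Q_t is connected and meets no foreign line. So it lies in one face of the arrangement of foreign lines. Let Π be the closure of that face. The path lies on its boundary, so Π has at least three sides and is a convex polygon.

The faces of Π at X_t are the four between edges 0 and 4. Its faces at Y_t are P_tX_tY_t and P_tY_tX_{t+1}. Each of these contains P_{t−1} or P_t. ∎

If the path goes all the way around Π, we stop it when it first closes up. This loses none of its edges.

The *scale* of a deep vertex is the power of two s with w/20 < s ≤ w/10.

**Lemma 11.** *The region K has a wall of size s within distance O(s) of the origin. In particular, the two sides of a strip are not both straight.*

*Proof.* Re-index so that w = β₁+β₄. For a hexagon, (2) gives ℓ₂+ℓ₃ = ℓ₅+ℓ₆ = w and |ℓ₁−ℓ₄| ≤ w.

Suppose first that K is a hexagon with min(ℓ₁,ℓ₄) ≤ 100w. Then K has diameter O(w). Two non-parallel long sides cannot both be straight, because Lemma 9 would put two different sequences on the line component. So one of them supplies the wall.

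In all other cases, sides 1 and 4 are long, and each has s consecutive central points within O(w) of the origin. It suffices to show that they are not both straight. Suppose they are.

Choose a central point u₀ = (i,j,k) beside the middle of side 1 (anywhere, for a strip). Put u_m = u₀+me and N = w+2. Then u₁,…,u_{N−1} lie in K, and u_N is a central point for side 4.

By Lemma 9(b), b_j−a_i = b_{j+N}−a_i. So Nh = 0 and φ(u_N) = φ(u₀). By Lemma 6(a), the closed edge path φ(u₀),…,φ(u_N) along A_i does not backtrack. It therefore visits every vertex of A_i.

The line A_{i+1} belongs to 𝒜, so it passes through some φ(u_m) with 1 ≤ m ≤ N. Its dual lies on the conic, so (M1) gives a_{i+1} = b_{j+m}. Hence a_i = b_{j+m−1}. For m > 1 this is impossible because u_{m−1} is clean. For m = 1 it is impossible because side 1 is not folded. ∎

## 7. Counting walls

**Lemma 12.** *Suppose N walls of size s, possibly from different models, have pairwise disjoint sets of flags. Then N = O(n²/s³ + n/s).*

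*Proof.* Choose generic affine coordinates, so that all vertices are finite and no line of 𝒜 is vertical. Cut each path where it meets the line at infinity and where its polygon has a vertical supporting line. This gives at most five pieces. Each piece is the graph of a convex function with Π just above it, or of a concave function with Π just below it.

Keep from each path a piece with at least s/40 corners. After a reflection if necessary, at least N/2 of these pieces are convex. Keep only those, and regard them as graphs of functions on open intervals.

Suppose a vertex of 𝒜 lies on one of these graphs. By Lemma 10, the face just above the vertex contains a point P_t of that wall. A face has three vertices, and a triple point is the middle entry of at most 12 ordered faces. Therefore

$$\text{each vertex of }\mathcal A\text{ lies on at most 36 of the graphs.}\tag{4}$$

Represent the line y = αx+β by the point (α,β). At each corner of each graph, choose two lines of 𝒜 through the corner whose slopes are consecutive among such lines and lie between the two slopes of the graph, inclusive. Join their dual points by a segment.

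These segments have no point of 𝒜* in their interiors, and distinct segments do not overlap. By (4), after removing repetitions we obtain a straight-line drawing of a simple graph with n vertices and E edges, where Ns = O(E). Assign each edge to one function that produced it.

A crossing of edges assigned to g and g′ corresponds to a line below both graphs that touches each at a single corner, the two corners being different. In particular g ≠ g′. For fixed g and g′, the segments joining these pairs of corners are distinct edges of the lower convex hull of the two graphs. Their projections to the x-axis therefore have disjoint interiors.

At most eight of these projected intervals contain an endpoint of the domain of g or of g′. On each of the others, g−g′ is defined and changes sign. Its first zero there gives a vertex of 𝒜 lying on both graphs. So the pair g, g′ contributes at most 8 crossings, plus one for each common vertex.

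Each graph contains O(s) vertices. By (4), the total number of crossings is O(N²+Ns). Now (F4) gives

$$(Ns)^3=O(n^3+n^2N^2+n^2Ns).$$

If the middle term is the largest, then N = O(n²/s³). Otherwise N = O(n/s). ∎

**Proposition 13.** *There are O(n²/s + ns) non-affine deep vertices of scale s. Their models involve O(n²/s³ + n/s) different cubics.*

*Proof.* Give each such vertex a wall by Lemma 11. Choose a maximal subfamily of these walls with pairwise disjoint sets of flags. Then every one of the walls shares a flag with a chosen wall.

Two walls sharing a flag have the same model, up to re-indexing. To see this, translate the indices so that the flag comes from the same lattice triangle x₀p₀q₀ in both. Both models realize the half-disc of lattice points with μ₁ < μ₁(x₀) within distance 50 of x₀. By Lemma 6(b), agreement of the two maps φ passes from this triangle across p₀q₀, and then from triangle to adjacent triangle in the half-disc. So the models share ten consecutive terms of each sequence, and (M3) applies.

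Consequently each of our vertices equals φ(u), where φ is the model of a chosen wall and u is one of the O(s²) lattice points within O(s) of that wall. Lemma 12 now gives both claims. ∎

## 8. Proof of the main results

**Lemma 14.** *Let F ∈ 𝒜, and let 𝒬 be an irreducible conic through F\*. There is at most one line L such that 𝒬 ∪ L is the cubic of a deep vertex on F.*

*Proof.* Index the model of such a vertex so that F* = a₀ and the a_i and b_j lie on 𝒬. Give S = 𝒜* ∩ 𝒬 the cyclic order of the real conic.

The map q ↦ q* ∩ B₀ extends to a homeomorphism from the real conic to B₀. It sends S∖{b₀} to vertices of 𝒜. For −2 ≤ i ≤ 1, it sends a_i and a_{i+1} to adjacent vertices. So one of the two open arcs between a_i and a_{i+1} contains no point of S except possibly b₀.

The same holds with b₁ in place of b₀. Since |S| > 4, it is the same arc both times, and so this arc contains no point of S.

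Thus a₋₂,…,a₂ are consecutive in S, and they are determined by F and 𝒬 up to reversal. By (F6), the chords a₋₂a₁ and a₋₁a₀ meet on L, and so do the chords a₋₁a₂ and a₀a₁. These two points of L differ by 2h ≠ 0, so they determine L. ∎

### Proof of Theorem 1

Let 𝒜 be simplicial, not a near-pencil, and suppose t₂ < εn². We show that 𝒜 belongs to ℛ(1) or ℛ(2).

**Step 1: constants.** Call a vertex *η-large* if it is deep and non-affine and its region has width w ≥ ηn. Sum Proposition 13 over the powers of two between R/40 and ηn, and add (1) and Proposition 4. This gives

$$\sum_{V\text{ not }\eta\text{-large}}\operatorname{ord}V\le C_R\,t_2+C\left(\frac1R+\eta\right)n^2,\tag{5}$$

where C is absolute and C_R depends only on R.

Put η₀ = κ/(2C) and α = η₀/100. Fix R large enough for the preceding sections, and so that

$$\frac1R\le\eta_0,\qquad \frac{1+C}{R}<\frac\kappa2,\qquad \frac{2(1+2C)}{R}<\frac{\alpha^2}{4}.$$

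Then take ε ≤ 1/(RC_R) sufficiently small. Since 3 ≤ t₂ < εn², we may thereby assume that n is as large as we wish in terms of R.

By (5) and (F3), there is an η₀-large vertex. Let Γ be its cubic and K its region.

**Step 2: no long side of K is curved.** Suppose one is. Lemma 10, applied to a wall of size ⌊w/10⌋, gives a set ℱ of at least αn foreign lines, no three of them concurrent. Let ℒ₁ and ℒ₂ consist of the lines A_i and B_j, respectively, that belong to 𝒜. By Lemma 7, each has at least αn members. Let Γ₁ and Γ₂ be the components of Γ carrying their duals.

Let Z be the union of the cubics of all (1/R)-large vertices. It contains Γ, and by Proposition 13 it has degree O_R(1).

Delete from ℱ, ℒ₁ and ℒ₂ every line whose dual lies on two irreducible components of Z. Also delete from ℱ every line whose dual lies on a line component of Z; there are at most two for each such component. Only O_R(1) lines are deleted, so each set retains at least αn/2 members.

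Each vertex lies on at most two lines of ℱ. So by (5), the number of pairs of distinct lines F ∈ ℱ and L ∈ 𝒜 for which F ∩ L is not (1/R)-large is at most

$$2(1+2C)n^2/R<\alpha^2n^2/4.$$

Some F ∈ ℱ therefore occurs in fewer than αn/2 such pairs. For this F, there are L₁ ∈ ℒ₁ and L₂ ∈ ℒ₂ such that both F ∩ L₁ and F ∩ L₂ are (1/R)-large.

In particular F* lies on Z, and hence on a unique component 𝒬. This component is not a line, and it is not contained in Γ because F is foreign. For m = 1, 2, the cubic of F ∩ L_m contains F* and L_m*, so it contains both 𝒬 and Γ_m.

It follows that 𝒬 is a conic, that Γ₁ and Γ₂ are lines, and that the two cubics are 𝒬 ∪ Γ₁ and 𝒬 ∪ Γ₂. By (M2), Γ₁ ≠ Γ₂. This contradicts Lemma 14.

**Step 3: the grid covers the plane.** Every long side of K is now folded or straight. By Lemma 9, the direction of such a side is determined by which sequence lies on the line component of Γ. So all long sides are parallel, and K is a strip, say with sides 1 and 4. By Lemma 11, at least one side is folded. If the other is straight, let F = f* be its line.

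Let Σ be the set of faces with a vertex in φ(K∩Λ). We know all these faces: Lemma 6(c) describes them at lattice points inside the strip, and Section 6 describes them at the boundary points p_t. Every edge of a face in Σ either has an endpoint in φ(K∩Λ), or is edge 0 or 4 at a vertex X_t of one of the two sides. This leaves three possibilities.

- An edge with an endpoint in φ(K∩Λ) lies on a model line, and both its faces belong to Σ.
- On a folded side, edges 0 and 4 coincide and lie on the C-line of x_t. The two faces on this edge contain P_{t−1} and P_t, so both belong to Σ.
- On a straight side, edges 0 and 4 lie on F.

Removing one line does not disconnect ℝP², so Σ contains every face. Conversely, every row contains a lattice point of K, so every model line belongs to 𝒜. Thus 𝒜 consists exactly of the model lines, together with F if there is a straight side.

**Step 4: identification.** Since 𝒜 is finite, h has finite order m > 10. Since one side is folded, the sequence (b_j) is a shift of (a_i).

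Translation by h extends to a real automorphism of order m of the conic. In suitable real projective coordinates, the conic is the unit circle and this automorphism is a rotation. The a_i are then the vertices of a regular m-gon.

Chords a_i a_{i′} with the same value of i+i′ modulo m are parallel, and by (F6) they pass through one point c_k. So the c_k are the m points at infinity of the chords. Taking polars with respect to the circle, the model lines become the sides and symmetry axes of a regular m-gon.

If both sides of K are folded, then 𝒜 ∈ ℛ(1). If one is straight, Lemma 9(b) shows that the group generated by h contains an element of order 2, so m is even. The lines λ(th) are then diameters. Hence f is the centre and F is the line at infinity, so 𝒜 ∈ ℛ(2). ∎

### Proof of Corollary 2

We use the following theorem of Raz, Sharir and de Zeeuw [RSZ, §6]. Take at most n points on each of three irreducible plane curves of degree at most d, not necessarily distinct. Then there are O_d(n^{11/6}) collinear triples of distinct points, one from each set, unless the union of the curves is a line or a cubic.

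We may assume ε < 1/2. A member of one of the three infinite families has at least (n−1)/2 collinear dual points. At most d of these lie on the curve, so n is bounded in terms of d.

Now let 𝒜 be sporadic. By Theorem 1 and (F2), Σ_{k≥4}(k−3)t_k ≥ εn²−3. Deleting a line lowers this sum by less than n. So for the subarrangement dual to the points on the curve, the sum is at least εn²/2−3.

Assign each of these points to a component of the curve. Among four collinear points, some three are not all assigned to a single cubic component. As no component is a line, the theorem above bounds the number of such triples by O_d(n^{11/6}). Each line contains at most d of the points, so the sum is O_d(n^{11/6}). Hence n is bounded in terms of d. ∎
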